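# Precedence Constraint Scheduling on Two Machines: The Approximation Threshold Is 6/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the approximability of $P2\mid\mathrm{prec}\mid C_{\max}$, non-preemptive scheduling of precedence-constrained jobs of arbitrary length on two identical machines. For every fixed $\varepsilon>0$, a deterministic algorithm achieves ratio $6/5+\varepsilon$ in quasipolynomial time, and achieving ratio $6/5-\varepsilon$ is NP-hard. Hence $6/5$ is the exact threshold for quasipolynomial algorithms, unless all of NP has such algorithms.

## 1. Problem and main theorem

An instance consists of a set $J$ of $n$ jobs, positive rational lengths $p_j$, and a strict partial order $\prec$. Each job runs without interruption on one of two identical machines. If $i\prec j$, then $i$ must finish before $j$ starts. We write $\mathrm{OPT}$ for the minimum makespan.

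**Theorem 1.1 (The two-machine threshold).** Fix $\varepsilon>0$.

(a) A deterministic algorithm finds a schedule of makespan at most $(6/5+\varepsilon)\mathrm{OPT}$ in time $2^{(\log n)^{O(1/\varepsilon)}}$ plus a polynomial in the input length.

(b) It is NP-hard to approximate $\mathrm{OPT}$ within $6/5-\varepsilon$, even for polynomially bounded integer lengths.

Part (b) uses the recent hardness theorem for uniform sparsest cut [2, 14], stated below as Theorem 8.1. We do not obtain polynomial time in part (a).

**The central algorithmic idea.** A few guessed chains per time interval locate part of an optimum schedule. The other jobs have short chains and long time windows, but their order is unknown. We impose an order on them that has a short description, and bound the resulting loss. A fixed-point argument chooses a length threshold for each interval, so that jobs below the threshold move into the places of jobs above it. This accounts for half of those places. The remaining jobs run beside other work, which is temporarily confined to one machine.

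**Previous results and status.** On two machines, the problem is polynomial for unit jobs [4] and for preemptive jobs [12]. It is NP-hard for lengths 1 and 2 [17]. Unit jobs were recently shown to be tractable on three machines by OpenAI [13], and on every fixed number of machines by Jansen [7]. This leaves arbitrary lengths as the main question. The approximability of precedence-constrained scheduling is the first problem on the list of Schuurman and Woeginger [16].

**Approximation algorithms.** Graham's list scheduling has ratio $3/2$ on two machines [6]. Coffman and Garey [3] proved that the non-preemptive optimum is at most $4/3$ times the preemptive one. Three equal jobs attain this factor, so no comparison with the preemptive optimum can do better.

Kulkarni, Li, Tarnawski and Ye [9] gave an almost quasipolynomial approximation scheme when jobs may be preempted without migration. They left the non-preemptive case open and identified an obstacle already for two machines. We know of no published ratio below $4/3$ for $P2\mid\mathrm{prec}\mid C_{\max}$.

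**Relation to earlier constructions and the new ideas.** Dynamic programming over sets with short Boolean descriptions follows [7, 13]. Separating jobs with short chains, and shrinking their windows by Hall's theorem, comes from Levey and Rothvoss [10]. Combinatorial versions of that separation appear in [5] and, for arbitrary lengths, in [8].

The layered graphs in our reduction were proposed by Bazzi and Norouzi-Fard [1]. Jansen and Ohnesorge [8] derived a property of this kind from the sparsest-cut theorem. We prove the version we need and claim no novelty for that step.

The new parts are the rounding theorem of Section 7 and the matching construction of Sections 8.2 and 8.3.

## 2. Schedules and a finite description language

**Road map.** This section defines a family of job sets, and Section 3 searches it. Section 4 explains the constant. Section 5 reduces part (a) to a structural theorem, proved in Sections 6 and 7. Section 8 proves part (b).

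The *volume* of $X\subseteq J$ is $p(X)=\sum_{j\in X}p_j$. Subsets inherit the transitive order.

**Lemma 2.1 (Insertion).** For any partial order, adding jobs of volume $v$ to a schedule of the other jobs costs at most $v$ in makespan. So does lengthening jobs by a total of $v$.

*Proof.* To add $j$, let $t$ be the last completion time of a scheduled predecessor, or $0$ if there is none. At most one job runs across $t$, and no successor of $j$ starts before $t$. Delay all starts from $t$ on by $p_j$, and run $j$ on a free machine. To lengthen a job, delay all starts from its old completion time on. ∎

Assume that $1/\varepsilon\ge4$ is an integer. Scale so that $p(J)=n/\varepsilon$. Round each length up to a nonnegative power of $1+\varepsilon$, and then up to an integer. This adds volume at most $3\varepsilon p(J)\le6\varepsilon\,\mathrm{OPT}$. The lengths are now integers with $O(\log n)$ distinct values, and $p(J)=O(n)$.

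Let $T$ be the optimum of the rounded instance. We assume that $n$ is large in terms of $\varepsilon$, since small instances can be solved by enumeration. Put
$$\Lambda=\lceil\log^3n\rceil,\qquad B=\Lambda^{1/\varepsilon},\qquad K=B^8.$$

For $j\in X\subseteq J$, let $s_j$ be the largest volume of a chain of predecessors of $j$ in $X$. Let $\kappa_j$ be the multiple of $p_j$ in $[s_j,s_j+p_j)$. A *batch* of $X$ consists of the jobs with a common pair $(\kappa_j,p_j)$. We write $p_b$ for the length of one job of batch $b$. The *canonical order* of $X$ sorts by $\kappa_j$, then by $p_j$, then by label.

**Lemma 2.2 (Batches).** If $i\prec j$ in $X$, the batch of $i$ is strictly earlier than that of $j$. If chains in $X$ have volume at most $c$, then $\sum_bp_b=O(c\log n)$.

*Proof.* We have $\kappa_i<s_i+p_i\le s_j\le\kappa_j$. For each length $p\le c$ there are at most $c/p+1$ batches. ∎

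**Definition 2.3 (The families).** The atoms are $J$ and the cones $\{i:i\preceq j\}$ and $\{i:j\preceq i\}$ for $j\in J$. The family $\mathcal F_K$ contains the Boolean combinations of atoms with at most $K$ leaves. The family $\mathcal G_K$ contains the unions of at most $K$ sets, each of which is a prefix of the canonical order of a member of $\mathcal F_K$.

## 3. The algorithm

**Algorithm 1 (Best described schedule).**

1. Generate $\mathcal G_K$.
2. A state records a set $X\in\mathcal G_K$ of started jobs, the latest start time, and each machine's last job with its completion time. All times are integers in $[0,p(J)]$.
3. A transition starts a job $j\notin X$ on one machine. All predecessors of $j$ must be in $X$, and $X\cup\{j\}$ must be in $\mathcal G_K$. The new start must be no earlier than the latest start or that machine's completion time. If the other machine's last job precedes $j$, it must have finished.
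4. Search from the empty state, and return a shortest schedule that reaches $X=J$.

## 4. A small example: the origin of the constant

This section is only an illustration. Suppose one machine runs a fixed sequence of jobs. The other offers places of lengths $1,10,100,1000$, in this order, with equal total volume of each kind. Matching jobs exist, but our imposed order is $1000,100,10,1$.

Only one kind of job can then use its own places. However, the jobs of lengths $10$ and $1$ can fill the places of lengths $100$ and $1000$. This uses half of the available time.

The other half of the jobs can run beside other work. Suppose that work is scheduled with ratio $\rho$, so that it takes time $\rho/2$ per unit of volume. Confining it to one machine costs an additional $1-\rho/2$ per unit. The ratio is reproduced when
$$\rho=1+\tfrac12(1-\rho/2),$$
that is, when $\rho=6/5$.

## 5. Correctness and running time

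Call a schedule *described* if its jobs can be listed by nondecreasing start time with every prefix in $\mathcal G_K$.

**Theorem 5.1 (A short described schedule).** There is a described schedule of makespan at most $(6/5+6\varepsilon+o(1))T$.

*Proof of Theorem 1.1(a).* In every reachable state, all started jobs except the two recorded ones have finished by the latest start. Hence every transition preserves feasibility.

Conversely, take the schedule of Theorem 5.1. Keep its machine assignment and start order, and start each job as early as these permit. All times become integers of size at most $p(J)$, so Algorithm 1 considers this schedule.

There are $n^{O(K)}$ formulas and $n^{O(K^2)}$ states and transitions. The theorem follows after rescaling $\varepsilon$. ∎

## 6. A hierarchy with short descriptions

Fix an optimum schedule. The objects in Sections 6 and 7 serve only the existence proof.

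### 6.1 Cells and cores

Put $\ell_k=T\Lambda^{-k}$. For $k\le0$, the only *$k$-cell* is $[0,T)$, and its *core* is $J$. For $k\ge1$, cut $[0,T)$ at the multiples of $\ell_k$ and at both ends of every job of length at least $\ell_k$. The pieces are the $k$-cells. There are at most $5T/\ell_k$ of them, and they refine the $(k-1)$-cells.

The *candidates* of a $k$-cell $C$ are the jobs that belong to the core of the enclosing $(k-1)$-cell, start in $C$, and are shorter than $\ell_k$. Their volume is at most $4\ell_k$. Remove a longest chain of candidates $B^6$ times. The core $J_C$ consists of all jobs $j$ with $x\preceq j\preceq y$ for some removed jobs $x,y$.

A core contains every job that lies between two of its members in the order. By induction, it therefore consists of candidates. The ends of the chains give it a formula with $2B^6$ leaves.

The other candidates are *dropped at scale $k$*. Within $C$, their chains have volume at most $4\ell_k/B^6$. Jobs dropped at some scale are *flexible*. All other jobs are *rigid*.

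Choose integers $\sigma_0\le0<\sigma_1<\cdots$ with common difference $1/\varepsilon$, and put $L_d=\ell_{\sigma_d}$. Call a job *exceptional* if, for some $d$, it is dropped at scale $\sigma_d$ or has length in $[L_d/\Lambda,\Lambda L_d)$. Each job is exceptional for at most three choices of $\sigma_0$. Fix a choice with exceptional volume at most $6\varepsilon T$.

The $\sigma_d$-cells are the *nodes of depth $d$*. Stop at the first depth $D$ with $\Lambda L_D\le1$, so that $D=O(\log n)$. Every node has $O(B)$ children.

### 6.2 Windows and the refined order

Let $I$ have depth $d$ and children $C_1,\ldots,C_s$. Each job of $J_I$ is of exactly one of three kinds:

- It belongs to the core of a child.
- It is *long*: its length is at least $L_{d+1}$. There are $O(B)$ long jobs, and they are rigid.
- It is an *own job* of $I$: it is dropped at a scale in $(\sigma_d,\sigma_{d+1}]$. We call $I$ its *owner*.

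Give each job a range $[a_j,z_j]$ of child indices. A job in the core of $C_i$ has range $[i,i]$. The range of a long job consists of the children it meets. For an own job put
$$a_j=1+\max_{x\prec j}z_x,\qquad z_j=\min_{j\prec y}a_y-1,$$
where $x,y$ run over the non-own jobs of $J_I$. The default values are $a_j=1$ and $z_j=s$. This range is the *window* of $j$.

No child core contains both a predecessor and a successor of $j$. Hence $a_j\le z_j+1$. If $j$ starts in $C_i$, then $a_j-1\le i\le z_j+1$. Both ends of the window are nondecreasing along $\prec$.

Own jobs with a common window form a *group*. Split each group into batches. Order the batches of $I$ lexicographically by window, and canonically within a group.

Define $\sqsubset$ on $J_I$ as follows.

- Within one child core, define it recursively.
- For two own jobs, put $x\sqsubset y$ if $a_x\le a_y$, $z_x\le z_y$, and the batch of $x$ is earlier.
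- For all other pairs, put $x\sqsubset y$ if $z_x<a_y$.

**Lemma 6.1 (The refined order).** The relation $\sqsubset$ is a partial order extending $\prec$. Every schedule for $\sqsubset$ becomes described after permuting jobs within batches. Summed over the batches of all nodes,
$$B^2\sum_bp_b=o(T).\tag{1}$$

*Proof.* The extension property follows from the definitions and Lemma 2.2. Jobs in one child core have identical relations to all other jobs of $J_I$, so for transitivity we may contract each core.

Let $x\sqsubset y\sqsubset w$. Non-own jobs satisfy $a\le z$, and own jobs satisfy $a\le z+1$. Unless $x$ and $w$ are both own jobs, the defining inequalities therefore give $z_x<a_w$. If both are own jobs, they give $a_x\le a_w$ and $z_x\le z_w$, with $a_x<a_w$ when $y$ is not an own job. Thus $x\sqsubset w$.

Jobs of one batch are interchangeable, so let them start in label order. A prefix of the start order then meets $J_I$ in some complete child cores, some long jobs, a canonical prefix of each group, and part of at most one further core. Recursing into that core gives a union of $O(DB^2)$ canonical prefixes. Each group is a Boolean combination of $J_I$, the child cores, the long jobs, and their cones. It has a formula with $O(B^7)$ leaves. Hence the prefix is in $\mathcal G_K$.

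Take a longest chain of own jobs at each node. These chains have total volume $O(DT/(\varepsilon B^6))$, because each scale contributes at most $20T/B^6$. Each node has $O(B^2)$ groups. Lemma 2.2 now gives (1). ∎

### 6.3 The template

**Lemma 6.2 (Template).** After deleting volume $(6\varepsilon+o(1))T$, the remaining jobs can be placed on two machines in $[0,T)$, ignoring precedence, so that:

1. Every job has a *class* $d$, meaning $\Lambda L_{d+1}\le p_j<L_d/\Lambda$. Its interval lies in one node of depth $d$ and is a union of children of that node.
2. The jobs of $J_I$ run inside $I$, and rigid jobs keep their original times.
3. Every own job of $I$ has class greater than the depth of $I$, and runs in a child belonging to its window.

*Proof.* Delete the exceptional jobs. Then delete every class-$d$ job that crosses a boundary between depth-$d$ nodes. The second deletion has volume $O(DT/\Lambda)$. Only the assertion about windows remains.

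Fix a depth $d$. Mark every endpoint of a $(\sigma_{d+1}-1)$-cell. Also mark the completion time of every long job that runs across such an endpoint. There are $O(T/(\Lambda L_{d+1}))$ marks. Regard each window as a closed time interval, which is a point if $a_j=z_j+1$.

Each surviving own job $j$ has a mark in its window. Indeed, it was dropped in a $k$-cell $C$ with $k<\sigma_{d+1}$. It has no predecessor in $J_C$ or no successor in $J_C$. Every non-own job of the owner's core that starts in $C$ and is comparable with $j$ belongs to $J_C$. If $j$ has no successor there, its window contains the right end of $C$. If it has no predecessor there, its window contains the later of the left end of $C$ and the last completion time of a long predecessor.

Fix a node and a length, and match its own jobs of that length to their original intervals, requiring each interval to lie in the job's window. For any set of these jobs, the union of their windows has at most as many components as the node has marks. Their original intervals lie in this union or in the two children adjacent to each component. By Hall's theorem, the unmatched volume is at most $4L_{d+1}$ per mark.

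Move the matched jobs and delete the others. Over all nodes and lengths, the loss is $O(DT\log n/\Lambda)=o(T)$. ∎

By Lemmas 2.1 and 6.1, Theorem 5.1 follows from the next statement.

**Theorem 6.3 (Rounding).** All but $o(T)$ volume of the template jobs can be scheduled, respecting $\sqsubset$, in time $(6/5+o(1))T$.

## 7. Rounding the template

### 7.1 The budget and the order of the construction

From now on, only template jobs are considered. The interval of a flexible job $x$ is its *slot*, also denoted by $x$. *Rigid time* is time during which a rigid job runs. Let $h_x$ be the amount of rigid time in slot $x$.

A depth-$d$ node is *ordinary*, *single* or *double* according as zero, one or two rigid jobs of class less than $d$ run during it. For a node $Z$, define:

- $w(Z)$: the rigid work done during $Z$, plus the volume of the flexible jobs in $J_Z$;
- $f(Z)$: the time in $Z$ during which exactly one rigid job runs and no flexible job of $J_Z$ runs;
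- $\beta(Z)=3w(Z)+2f(Z)$.

The quantity $\beta$ is our budget for five times the makespan. Counting moment by moment gives $\beta(\mathrm{root})\le6T$. It also gives $\beta(Z)\ge5|Z|$ for single nodes and $\beta(Z)=6|Z|$ for double nodes. For an ordinary node,
$$\beta(I)=\sum_{C\text{ child of }I}\beta(C)+\sum_{x\text{ own}}(3p_x-2h_x).\tag{2}$$

Until Section 7.4, we treat each batch as divisible volume. An owner may *book* volume of a class-$c$ batch at a time $t$ in one of its slots. The booked volume is stored at its *host*: the shallowest node containing $t$ that is single or has depth $c$.

The *load* $e(Z)$ is the volume stored at or below $Z$ by proper ancestors of $Z$. We maintain $e(Z)\le w(Z)$. An ordinary node with equality is *full*. It can be executed in time $w(Z)$, with its core on one machine and its load on the other.

We work from the root downwards. Each *processed* node first receives a *plan*, which runs the volume stored at that node beside some of its children. Those children are *covered*. The node then books its own jobs. Its uncovered ordinary children that are not full are processed next. The root has the empty plan. Ordinary nodes of depth $D$ have $w=0$ and are full, so the construction ends.

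### 7.2 Booking by thresholds

Let $I$ be processed. Its plan declares some ordinary and single children *available*. An own job is *trapped* if its window contains no available ordinary child. Only untrapped jobs, and only their slots, take part in booking.

Give each available child $C_i$ a threshold $\theta_i$. It ranges over $[-1,T]$ if $C_i$ is ordinary, and over $[-2,T]$ if $C_i$ is single.

Lay the untrapped batches along $[0,1]$ in batch order, in proportion to their volumes. Send position $\xi$ to the available child in its window that maximizes
$$\theta_i+\frac{\xi i}{\Lambda s},\tag{3}$$
where $s$ is the number of children. Ties occur at only finitely many positions. The amount of each batch sent to each child is continuous in the thresholds.

This distribution respects $\sqsubset$. Suppose $b\sqsubset b'$, and volume of $b$ goes to a later child than volume of $b'$. Then both children lie in both windows. Adding the two optimality inequalities for (3) gives a contradiction.

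In a child with threshold $\theta$, a clock runs from the left end. The received batches become *current* one after another, each until it is used up. The current batch leaks at rate $1/\Lambda$, and leaked volume is deleted.

Consider a slot $x$ of length $q$ with $h_x>0$. Booking takes place in the initial fraction
$$\phi_x=\min\{1,\Lambda(q-\theta)^+\}$$
of this slot. If the current batch has job length $p$, put
$$k=\max\{1,\lfloor q/p\rfloor\},\qquad r=q-(k-1)p.$$
The first applicable row below gives the booking rate and an *allowance* per unit of time.

| Case | Booking rate | Allowance density |
|---|---|---|
| An ordinary node on the path from the child to the host is full | $0$ | $0$ |
| The host is single, or the slot has a smaller class than the batch | $1$ | $0$ |
| Otherwise | $kp/q$ | $r/q$ |

If $\theta<0$ and the host is ordinary, add $\Lambda|\theta|$ to the rate in the last two rows. Outside the initial fraction, the allowance density is $2$. Slots without rigid time have no bookings and no allowance. The allowance will pay for twice the rigid time left without a partner.

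If the clock reaches the right end, it continues and uses the remaining volume at rate $1$. This volume is *spare*. It is executed after the child, batch by batch and two jobs at a time.

**Lemma 7.1 (Equilibrium thresholds).** There are thresholds such that:

1. No single child has spare volume.
2. In every child with $\theta_i<T$, the clock reaches the right end.
3. The total allowance is at most the booked volume plus $O(|I|/\Lambda)$.

*Proof idea.* The threshold acts as a price. Every job is sold at a price at least as high as the price at its own slot.

*Proof.* Let $E_i$ be the clock's finishing time minus the right end of $C_i$. The consumption of one batch is continuous in the threshold, its starting time and the existing loads. Indeed, it is obtained from integrals of the rates by taking sums, and minima with residual capacities. The leak makes it strictly increasing in time. Induction over the batches shows that the loads and $E_i$ are continuous in the thresholds.

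Apply Brouwer's theorem to the map $\theta_i\mapsto\theta_i-E_i$, clipped to the permitted ranges. At a fixed point, $E_i>0$ occurs only at the lower limit, and $E_i<0$ only at $T$. A single child with threshold $-2$ receives nothing, because each untrapped window contains a threshold of at least $-1$. This proves the first two assertions.

Put $\pi_p(\theta)=\min\{1,\theta^+/p\}$. At every time in a slot of length $q$,
$$\text{allowance density}+\pi_p(\theta)\cdot\text{booking rate}\le1+\pi_q(\theta)+1/\Lambda.\tag{4}$$
Outside the initial fraction, this follows from $\theta>q-1/\Lambda$. Inside it, the claim is immediate if $\theta\le0$ or one of the first two rows applies. In the last row, it follows from
$$r+k\min\{p,\theta\}\le q+\theta.$$

Let $X$ be the untrapped jobs whose slots lie in available children with threshold above $-1/2$. Write $\theta(x)$ for that threshold. In the other available children, allowance arises only while the booking rate is at least $\Lambda/2$. It totals $O(|I|/\Lambda)$ there.

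By (3), the batch of each $x\in X$ is sent only to thresholds of at least $\theta(x)-1/\Lambda$. In particular, none of it becomes spare. Up to $O(|I|/\Lambda)$, the booked volume is therefore at least $p(X)$, and its total price under $\pi$ is at least $\sum_{x\in X}p_x\pi_{p_x}(\theta(x))$. Integrating (4) over the slots of $X$ and cancelling the prices proves the last assertion. ∎

### 7.3 Plans

A booking of a class-$c$ batch at time $t$ is *void* unless that batch is current throughout the depth-$c$ node containing $t$. Void bookings remain in the construction as placeholders. Those of batch $b$ lie in $O(B)$ nodes of length at most $L_c\le Bp_b$. By (1), these nodes have total length $o(T)$.

Let $I$ be processed and have depth $d\ge1$. A class-$d$ slot in $I$ is *active* if it has a nonvoid booking of a class-$d$ batch. Since $I$ is processed, that booking used the last row of the table. Thus an active slot $x$, with batch $b(x)$, has
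$$\text{booked volume}\ge\phi_xk_xp_{b(x)},\qquad\text{allowance}=\phi_xr_x+2(1-\phi_x)p_x.\tag{5}$$

Any other slot that meets $x$ either has no rigid time or meets $x$ only in children with $w=0$. Hence the children in $x$ have no load. No active slot contains another, and children shared by two active slots contain no work.

**Rearrangement.** Merge consecutive double children with the same two long jobs into one *guard*.

Under each long job $R$, move the active slots contained in its interval to the end of that interval. If an active slot or another long job runs across the end of $R$, put them immediately before it. The moved children contain only work of $R$, so no order constraint is affected.

An ordinary child outside all active slots is *free*.

**Covers.** A plan is a family of disjoint *covers*. A cover consists of a run of consecutive children and guards, together with class-$d$ jobs from batches stored at $I$. One job in the plan may be truncated. The available children are the uncovered ordinary and single children outside active slots. Thus an own job is trapped exactly when all free children in its window are covered.

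If a trapped job's slot is covered, the job is *parked*. It is parked in the last free child of its window if that child comes after its slot, and otherwise in the child containing its slot. If the last child of a cover is free, we may declare any part of its parked volume spare instead.

The *room* of a covered child is
$$w(C)+\text{parked volume}-e(C)\ge0.$$
It depends only on decisions to its left. A guard of length $g$ has room $2g$. For a child in an active slot, the room lies between its rigid time and its length, and does not depend on decisions within that slot.

To execute a cover, the first machine runs the cores, the parked jobs and the long jobs in child order. A long job entering from the left comes first, and one leaving to the right comes last. The second machine runs the class-$d$ jobs and the children's loads. If one long job runs across both ends, we require that it is the only work on the first machine.

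For a cover with total room $\rho$ and class-$d$ volume $y$, define the *penalty*
$$3(y-\rho)^++2(\rho-y)^+.$$
If the two machines have volumes $M_1$ and $M_2$, then
$$5\max\{M_1,M_2\}=3M_1+2M_2+\text{penalty}.\tag{6}$$

Let $\Pi(I)$ be the sum of the penalties minus the total length of uncovered guards. Let $u_x$ be the uncovered rigid time in an active slot $x$.

**Lemma 7.2 (A plan for given prices).** Suppose jobs of each batch can be bought in any number at a nonnegative price per job. Let $\lambda_x$ be the price for batch $b(x)$. For every set $X$ of active slots, some plan satisfies
$$2\sum_{x\in X}u_x+\Pi(I)+\text{price paid}\le\sum_{x\in X}(r_x+k_x\lambda_x)+O(L_d/\Lambda).$$

*Proof idea.* A job that overshoots its slot causes a loss only if it ends inside a guard. We can then buy another job, or retreat and collect the lengths of the guards. One of these choices eventually pays for itself.

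*Proof.* Sweep from left to right. Whenever the jobs of a cover run out in a child that is not a guard, end the cover with that child. After declaring excess parked volume spare, the penalty is $O(L_{d+1})$. There are $O(L_d/(\Lambda L_{d+1}))$ active slots, so these penalties fit in the error term. We ignore them below.

Call a step *affordable* if its cost is at most the sum of $r_x+k_x\lambda_x$ over the slots of $X$ that it finishes.

Let $x$ be the next unfinished slot of $X$, and leave the children before it uncovered. Write $p,k,r,\lambda$ for its parameters, and let $a\le p_x$ be its remaining room. The *short fill* covers the beginning of this room with
$$k'=\min\{k,\lfloor a/p\rfloor\}$$
jobs and leaves the rest uncovered. It costs at most $2(a-k'p)+k'\lambda$.

If $k'=k$, then $a-kp\le r-p\le r/2$, so the short fill is affordable. Otherwise $a-k'p\le r$, and the short fill exceeds its budget by at most $r-\lambda$. We may therefore assume $k'<k$ and $\lambda<r$.

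For $j\ge1$, let *stop $j$* be the point at which a cover of $k'+j$ jobs runs out. Let $P_j$ be the sum of $r_y$ over the slots $y\in X$ that this cover finishes. Let $G_j$ be the total length of the guards it enters. Put $P_0=r$ and $G_0=0$. At stop $j$ we have the following options.

- *End the cover.* Outside a guard, this is affordable if $P_j\ge(j-1)\lambda$. The same holds at the end of $I$, where we truncate the last job.
- *End at a guard.* Suppose the stop uses room $t$ of a guard of length $g$. We may exclude the guard or include it, at an additional cost of
$$\min\{3t-g,\ 2(2g-t)\}\le2g.$$
This is affordable if that cost is at most $P_j-(j-1)\lambda$.
- *Retreat from a guard.* Use short fills for all the slots reached, and leave everything else uncovered up to and including the guard. This is affordable if $G_j\ge P_j-\lambda$.

Take the first affordable option. We claim that if all options have failed through stop $j$, where $j=0$ or $j$ is the last stop in its guard, then
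$$G_j\ge j\lambda,\qquad P_j>G_j+\lambda.\tag{7}$$
This holds for $j=0$. Given (7), stop $j+1$ is affordable unless it lies in a new guard. Suppose it uses room $t\le p$ of a guard of length $g$, and both options fail. Failure of retreat gives
$$P_{j+1}-j\lambda>g+\lambda.$$
Failure of ending then gives $2g>g+\lambda$ and $3t-g>g+\lambda$. The first inequality is $g>\lambda$, which proves (7) if this is the only stop in the guard.

The second inequality gives $t+2p\ge3t>2g$, so there is no third stop in the guard. If a second stop exists and fails, then
$$g<2(2g-t-p)\le4g-4t<\frac{4g-4\lambda}{3}.$$
Thus $g>4\lambda$, and (7) holds after that stop. This proves the claim. An affordable option is therefore found no later than the end of $I$. The sweep continues after it, possibly in the middle of a slot.

Finally, merge covers that meet inside an active slot. This does not increase the penalties. If a long job runs across the start of a merged cover, that cover begins at the start of an active slot. By the rearrangement, only active slots and possibly one final guard lie between that point and the job's end. Hence the requirement on long jobs is satisfied. ∎

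**Lemma 7.3 (Plans for the booked volumes).** Plans can be chosen depth by depth so that
$$\sum_I\Bigl(\Pi(I)+2\sum_{x\text{ active in }I}u_x\Bigr)\le\text{total allowance of active slots}+o(T).$$
For each batch, the volume used by plans equals its volume stored at processed nodes, up to errors that sum to $o(T)$.

*Proof.* Fix $I$, and let $y_b$ be the volume of batch $b$ stored at $I$. Let $A$ be the allowance of its active slots. The *cost* of a plan is $\Pi(I)+2\sum_xu_x$. We claim that some convex combination of plans uses exactly $y$ and costs at most $A+O(L_d/\Lambda)$.

By linear programming duality, it suffices to find, for each real vector $\mu$, a plan whose volumes $y'$ satisfy
$$\text{cost}+\mu\cdot(y'-y)\le A+O(L_d/\Lambda).$$

Suppose the least coordinate $\mu_b$ is negative. Cover all of $I$ using batch $b$. The cost is zero. The volume used is $w(I)-\sum_Ce(C)$, which is at least the sum of the coordinates of $y$ because $e(I)\le w(I)$. The inequality follows.

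Suppose instead that $\mu\ge0$. Put $\lambda_x=\mu_{b(x)}p_{b(x)}$. By (5),
$$A+\mu\cdot y\ge\sum_x\min\{2p_x,\ r_x+k_x\lambda_x\}.$$
Apply Lemma 7.2 to the slots where the second term is smaller. Each other slot has $2u_x\le2p_x$. This proves the claim.

Now consider all processed nodes of depth $d$ together. Minimize the total cost over convex combinations, prescribing only the total volume of each class-$d$ batch. In a basic optimum solution, the number of nodes with more than one plan is at most the number of these batches. Choose any one plan at each such node. Each choice causes an error of $O(L_d)$. Since $L_d\le Bp_b$ for class-$d$ batches, (1) bounds the total error. The terms $O(L_d/\Lambda)$ sum to $O(DT/\Lambda)$. ∎

### 7.4 Assembling the schedule

Execute the covers and uncovered children of a processed node from left to right.

- An uncovered guard runs as in the template.
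- An uncovered single child runs its long job on one machine. The other machine runs its core, its load, and the trapped jobs whose slots it contains. These fit, because each replaces a disjoint part of the template.
- An uncovered ordinary child is executed as a full node or recursively. Then its spare volume, and the trapped jobs whose slots it contains, run two at a time.

At each junction, at most one long job continues. It keeps its machine, and any pause is removed by running the rest of that job earlier.

**Order among own jobs.** Consider a maximal run of children containing no available ordinary child. Within this run, the execution of own jobs depends only on their volume in each child. Redistribute that volume, keeping these totals and respecting windows, to maximize
$$\sum(\text{batch number})\cdot(\text{child index})\cdot(\text{volume}).$$
If $b\sqsubset b'$ were inverted, both children would lie in both windows, and an exchange would increase the sum. A trapped job has its whole window in the run, so it cannot be inverted with a job outside. Together with (3), this shows that the children assigned to own jobs respect $\sqsubset$.

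Within an available ordinary child, batches were current in batch order. Leave empty all places of a batch that arise from nodes where it is void. A batch used in a plan is then the only batch of its owner in that node. Every other load is executed in batch order. Hence order within the child is also respected.

An own job is incomparable with the core and the long jobs of every child in its window. The remaining relations therefore follow from the left-to-right execution.

**From volume to jobs.** Call a child of a processed node *terminal* if it is not processed itself. Round the volume of each batch in each terminal node down to whole jobs. Round volume executed two at a time down to pairs, and leave truncated jobs out.

Each batch has $O(B)$ roundings in children of its owner, or in nodes where it starts or stops being current. Their total is $o(T)$ by (1). A terminal node of depth $d$ has at most $D$ further roundings, each smaller than $L_d/\Lambda$. These total $O(D^2T/\Lambda)$.

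Truncation, leakage, void bookings and the errors of Lemma 7.3 also lose $o(T)$ volume. Delete the jobs left without a place, and leave surplus places empty.

### 7.5 The makespan

For an untrapped own job $x$ of a processed node, define its *vacancy* $v_x$ as follows. Take the rigid time of its slot outside covered children and full nodes. Subtract the volume booked during that time at single hosts. For trapped jobs put $v_x=0$. Let $Y$ be the total booked volume, and let $\Pi=\sum_I\Pi(I)$.

**Lemma 7.4 (Accounting).** The makespan $M$ of the assembled schedule satisfies
$$5M\le6T+2\sum_xv_x+\Pi-Y+o(T).$$

*Proof.* Charge five times the makespan as follows.

- By (6), a covered or full terminal node $Z$ costs $3w(Z)=\beta(Z)-2f(Z)$. In addition, we pay $2$ per unit of booked volume, $3$ per unit of parked volume, and the penalties.
- An uncovered single child costs at most $\beta(Z)$. We write this as $\beta(Z)-2e(Z)$ plus $2$ per unit of booked volume.
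- An uncovered guard costs its budget minus its length.
- Volume executed two jobs at a time costs $5/2\le3$ per unit.

By (2), the terminal budgets sum to at most $6T-\sum_x(3p_x-2h_x)$, where $x$ runs over the own jobs of processed nodes.

The terms $-3p_x$ pay all charges per unit of own volume and leave $-Y$. For a covered or full node $Z$, the quantity $f(Z)$ is at least the rigid time in $Z$ of the slots of these jobs. Thus the terms $-2f(Z)$ and $-2e(Z)$ reduce each $2h_x$ to $2v_x$. The only exception is a trapped job left in a single child. Such a job has no charge and contributes $-3p_x+2h_x\le0$. ∎

*Proof of Theorem 6.3.* Compare vacancies with allowances. Where the allowance density is $2$, it pays for twice the vacancy. The first row of the table leaves no vacancy. Nor does a booking at a single host.

In the second row with an ordinary host $Z$, the host lies inside the slot, so $w(Z)\le|Z|$. Booking throughout $Z$ makes $Z$ or an ancestor full. The exceptions are void bookings and one host at the end of the used fraction of each slot. That host has length at most $p_x/\Lambda$. The exceptions total $o(T)$.

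In the last row, suppose the slot has a larger class than the batch. The booking rate is then at least $\Lambda^2$, so the total time involved is $o(T)$. If the classes agree, the booking is void, or its slot has no vacancy, or its slot is active. Active slots satisfy $v_x\le u_x$ and are handled by Lemma 7.3. Slots outside available children are covered or have no rigid time.

Consequently, Lemma 7.1 gives
$$2\sum_xv_x+\Pi\le\text{total allowance}+o(T)\le Y+o(T).$$
Lemma 7.4 yields $5M\le6T+o(T)$. ∎

This completes the proofs of Theorems 5.1 and 1.1(a).

## 8. The matching lower bound

Notation in this section is independent of the preceding sections.

### 8.1 Layered graphs

**Theorem 8.1 (OpenAI [14], in the form of Bonnet [2, Lemma 3]).** There is $\eta>0$ such that, for every integer $h\ge1$, the following problem is NP-hard for some constant $W$. Given a graph on $n_0$ vertices with nonnegative rational edge weights of total at most $W$, distinguish:

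- **Yes:** Some cut of weight at most $1$ has at least $\eta n_0$ vertices on each side.
- **No:** Every vertex set $U$ has cut weight at least $h|U|(n_0-|U|)/n_0^2$.

**Lemma 8.2 (Layered gap).** Fix integers $N,Q$ and $\delta>0$. Consider a graph with layers $V_1,\ldots,V_N$ of common size $\nu$, and arcs from each layer to the next. It is NP-hard to distinguish:

- **Yes:** The vertices can be assigned to lanes $1,\ldots,Q$, nondecreasing along arcs, with at least $(1-\delta)\nu/Q$ vertices of each layer in each lane.
- **No:** Any two sets of at least $\delta\nu$ vertices in consecutive layers are joined by an arc.

*Proof idea.* Reduce the degree and take a large power. Lanes count the coordinates on one side of the sparse cut. In the no case, we use Marton's coordinatewise coupling [11].

*Proof.* Choose constants in this order: $\alpha$ small, $C$ large, $\beta$ small, $h$ large, and $R$ large.

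Start from Theorem 8.1, and put $M=n_0^2$. Replace an edge of weight $w$ by $\lceil Mw\rceil$ parallel edges. Replace each vertex $v$ by a cloud of $Rn_0+\deg(v)$ vertices, attaching its edges to distinct cloud vertices. Put a constant-degree graph of edge expansion at least $1$ on each cloud, as in [15].

The resulting graph has vertex set $\Omega$ and degree at most an absolute constant $\Delta$. Let $\mu$ be the uniform measure on $\Omega$, and put
$$\kappa=\frac{hM}{3\Delta|\Omega|}.$$
For large $R$, we have $hM\le|\Omega|$ and $\kappa$ is as small as desired. Moreover, the measure of a union of clouds differs by at most $\beta$ from the corresponding fraction of original vertices.

Put $t=\lceil(C/\kappa)^2\rceil$, which is bounded by a constant. Every layer is a copy of $\Omega^t$. Join $x$ to $y$ if their coordinates have distance at most $2$, with at most $\alpha\sqrt t$ exceptions.

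*The yes case.* Let $A$ be the union of the clouds on one side of the sparse cut. At most $2M$ edges leave it. Let $F(y)$ count the coordinates of $y$ in $A$. Let $F^*(y)$ be the maximum of $F$ over first-layer vertices with a path to $y$. Then $F^*$ is nondecreasing along arcs, and
$$F(y)\le F^*(y)\le F(y)+N\alpha\sqrt t+Z(y),$$
where $Z(y)$ counts coordinates within distance $2N$ of an endpoint of a cut edge. Its mean is at most
$$4tM\Delta^{2N+1}/|\Omega|\le24C\Delta^{2N+2}\sqrt t/h\le\alpha\sqrt t.$$

The variable $F$ is binomial with variance at least $\eta t/4$. For small $\alpha$ and large $t$, the central limit theorem makes $F^*$ arbitrarily close in distribution to the corresponding normal variable, in every layer. Cutting at the $Q$-quantiles of that normal distribution gives the lanes.

*The no case.* For $U\subseteq\Omega$, put $m(U)=\min\{\mu(U),1-\mu(U)\}$. Round $U$ by majority to a union $U'$ of clouds. Expansion within the clouds gives
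$$|\partial U|\ge|U\triangle U'|,\qquad |\partial U|\ge|\partial U'|\ge\frac{hM}{2}\bigl(m(U)-\beta-\mu(U\triangle U')\bigr).$$
Hence $|\partial U|\ge hM(m(U)-\beta)/3$. The closed neighbourhood $\Gamma(U)$ therefore satisfies
$$\mu(\Gamma(U))\ge\mu(U)+\kappa(m(U)-\beta).$$

Let $\pi=(1+g)\mu$ be any distribution on $\Omega$. By the max-flow min-cut theorem, it has a coupling with $\mu$ in which the distance exceeds $1$ with probability
$$\max_U\bigl(\pi(U)-\mu(\Gamma(U))\bigr)\le\kappa\beta+\int(|g|-\kappa)^+\,d\mu\le\kappa\beta+\frac{3D(\pi\|\mu)}{\kappa}.$$
Here $D$ is relative entropy. The last inequality uses $(1+g)\ln(1+g)-g\ge\min\{g^2,|g|\}/3$.

Take the uniform distribution on a subset of $\Omega^t$ of measure at least $\delta$. Couple it with $\mu^t$ one coordinate at a time. By the chain rule for relative entropy, the expected number of coordinates at distance greater than $1$ is at most
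$$t\kappa\beta+3\ln(1/\delta)/\kappa\le\alpha\sqrt t/2.$$
Given two such subsets, join their couplings through $\mu^t$. Some resulting pair has at most $\alpha\sqrt t$ coordinates at distance greater than $2$, and is therefore an arc. ∎

### 8.2 An order that wastes half of the capacity

Let $u$ be a large integer, and put $K=u^2$, $Q=u^3$ and $N=K^Q$. Identify the leaves of the complete $K$-ary tree of height $Q$ with the unit intervals of $[0,N]$. A *block* is the interval below an internal vertex. Write $A^*$ for the interval below the last child of block $A$.

Give the leaves a total *size order*. To compare two leaves, take their lowest common block $A$. If one lies in $A^*$, it is larger. Otherwise the left leaf is larger.

At the right end of each block $B$, put a *station*. It contains one *bay* for each leaf of $B$, in left-to-right order. Stations at the same point are ordered by increasing height. Every leaf has supply $1$, and every bay has capacity $1/Q$.

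A leaf $x$ may ship to the bay of $y$ in the station of $B$ if $x$ is no larger than $y$ and does not lie to the right of $B$. A shipment is *monotone* if, whenever $x$ is left of $x'$, no bay used by $x$ comes after a bay used by $x'$.

**Lemma 8.3 (Monotone shipments).** Every monotone shipment has volume at most $(1/2+O(1/u))N$.

*Proof.* First consider shipments from $x\in B$ to the station of $B$. If $x\in B^*$, the bay also belongs to a leaf of $B^*$. All such bays have total capacity $N/K$.

Call $B$ *deep* if its station receives something from $B\setminus B^*$. Monotonicity excludes another deep block inside $B^*$. Thus the intervals $B^*$ of deep blocks are disjoint. Their stations have total capacity at most $KN/Q$.

In every other shipment, $x$ is left of $B$. Let $A$ be the lowest block containing both. The size order forces $B\subseteq A^*$, and we say that the shipment *passes through $A$*.

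Let $m_A$ be the volume passing through $A$, and ignore blocks with $m_A=0$. Let $a$ be the left end of $A^*$. Let $\xi$ be the left end of the first leaf involved, and $\tau$ the position of the last station involved. Supplies and capacities give
$$I_A:=[a-m_A,a+m_A]\subseteq[\xi,\tau]\subseteq A,\qquad m_A\le|A|/K.$$

Discard every block whose right end is the left end of some last child. These are at most a $1/(K-1)$ fraction of the blocks of each height. The lost volume is at most $QN/(K(K-1))$.

Suppose two remaining intervals $I_A,I_{A'}$ overlap, with $A'$ the lower block. The point $a$ is a multiple of $|A'|$ and is not the right end of $A'$. The interval $I_{A'}$ lies within the last $2|A'|/K$ of $A'$. Hence $|A'|\le2m_A$.

Moreover, $A'$ contains $\xi$ or $\tau$. Otherwise it lies in $(\xi,a]$ or $[a,\tau)$. In the first case, its shipments cross the one from the leaf at $\xi$. In the second, they cross the one to $\tau$.

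For each $A$, there are thus at most four such blocks $A'$ of each height. Their shipments total at most $16m_A/K$. Discarding all of them loses at most $16N/K$.

The remaining intervals $I_A$ have disjoint interiors, so their shipments total at most $N/2$. All other terms above are $O(N/u)$. ∎

### 8.3 The recursive instance

Put $\gamma=1/u$, and take a graph from Lemma 8.2 with these $N,Q$ and $\delta=\gamma^3$. Identify its layers with the leaves from left to right. Give the $i$th largest leaf $x$ the length
$$p_x=\frac{\gamma^i}{Q\nu},$$
and put $\zeta=\gamma\min_xp_x$.

The instance $\mathcal I_0$ has two independent jobs of equal length. We build $\mathcal I_{s+1}$ from $\mathcal I_s$. In a *series*, every job of one part precedes every job of the next.

Replace each bay of leaf $y$ by a series of $1/(Qp_y)$ periods. A period is a series consisting of one *hole job* of length $p_y$, followed by a *filler* of volume $p_y/\gamma$. A filler is a series of copies of $\mathcal I_s$, each scaled to volume $\zeta$. The *frame* is the series of all bays.

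For each leaf $x$, add $1/p_x$ *loose jobs* of length $p_x$. Distribute them equally among the vertices of $V_x$. An arc makes every job of its tail precede every job of its head. The loose jobs of $x$ are also preceded by the whole frame before the station of the height-one block containing $x$.

Hole jobs and loose jobs each have volume $N$, and fillers have volume $N/\gamma$. The output is $\mathcal I_{u^2}$. It has polynomial size, and its lengths scale to polynomially bounded integers.

**Lemma 8.4 (Completeness).** In the yes case, the optimum of $\mathcal I_s$ is at most $1/2+s\delta$ times its volume.

*Proof.* Use induction, and execute the frame part by part. Run the lane-$i$ jobs of leaf $x$ beside the hole jobs in its bay at height $i$. At most a $\delta$ fraction of the loose volume does not fit. Omit it for now.

The position of this bay increases with both $x$ and $i$. Lanes do not decrease along paths, so all precedence constraints hold. Insert the omitted jobs by Lemma 2.1. The makespan for $\mathcal I_{s+1}$ is at most
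$$N+(1/2+s\delta)N/\gamma+\delta N,$$
which proves the claim. ∎

The *overlap* of a schedule is the time during which both machines are busy. Let $\omega_s$ be the maximum overlap for $\mathcal I_s$, divided by its volume. The optimum makespan is $1-\omega_s$ times the volume.

**Lemma 8.5 (Soundness).** In the no case,
$$\omega_{s+1}\le\frac{\omega_s/\gamma+1-\omega_s/2+O(\gamma)}{1/\gamma+2}.$$

*Proof.* Fix a schedule of $\mathcal I_{s+1}$. For a loose job $j$, let $o_j$ be its overlap with the frame, and let $h_j$ be its overlap with hole jobs.

Every hole job met by $j$, except the last, is followed by a filler executed entirely during $j$. A hole job shorter than $j$ has length at most $\gamma p_j$. Shorter hole jobs therefore contribute at most $2\gamma p_j$ to $h_j$.

For each leaf, disregard the first and last $\gamma$ fraction of its loose jobs, by start time. By the no case of Lemma 8.2, one of the last jobs of each leaf precedes one of the first jobs of the next leaf. Jobs of one leaf have equal length. Thus all remaining jobs of a leaf finish before any remaining job of the next leaf starts.

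The overlaps of the remaining jobs with hole jobs that are at least as long form a monotone shipment. Lemma 8.3 gives
$$\sum_jh_j\le(1/2+O(\gamma))N.$$

Write $\omega=\omega_s\le1/2$. Copies of $\mathcal I_s$ with total volume at least $o_j-h_j-2\zeta$ run entirely beside $j$. They have no internal overlap, and different loose jobs account for different copies. The overlap between frame jobs is therefore at most
$$\omega\Bigl(N/\gamma-\sum_j(o_j-h_j-2\zeta)\Bigr).$$

The overlap between frame jobs and loose jobs is $\sum_jo_j$. The overlap between loose jobs is at most
$$\tfrac12\sum_j(p_j-o_j)\le(1-\omega)\sum_j(p_j-o_j).$$
Adding these bounds gives total overlap at most
$$\omega N/\gamma+(1-\omega)N+\omega\sum_jh_j+\gamma N.$$
Divide by the volume $(1/\gamma+2)N$. ∎

*Proof of Theorem 1.1(b).* Lemma 8.5 can be written as
$$\omega_{s+1}-\frac25\le\frac{1-\gamma/2}{1+2\gamma}\Bigl(\omega_s-\frac25\Bigr)+O(\gamma^2).$$
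After $u^2=\gamma^{-2}$ rounds, we have $\omega_{u^2}\le2/5+O(\gamma)$. In the no case, the optimum is therefore at least $3/5-O(\gamma)$ times the volume. In the yes case, Lemma 8.4 bounds it by $1/2+\gamma$ times the volume. The ratio exceeds $6/5-\varepsilon$ when $u$ is large. ∎

## 9. Summary and open problem

On two identical machines, precedence-constrained jobs of arbitrary length can be scheduled within $6/5+\varepsilon$ of the optimum in quasipolynomial time. Every fixed ratio below $6/5$ is NP-hard.

**Open problem.** Can ratio $6/5+\varepsilon$ be achieved in polynomial time? Our states record the progress of every group along a path of the hierarchy. The exact unit-job algorithms [7, 13] avoid such an accumulation by exchanging jobs, which relies on equal lengths. The threshold for each fixed number $m\ge3$ of machines also remains to be determined.
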